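\documentclass[oneside,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\Sp}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\jp}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\title[]{Virtual levels of multi-particle Schr\"odinger operators with critical subsystems and why the Efimov effect is absent for four particles but not for five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We study $N$-body Schr\"odinger operators with short-range pair potentials in dimension $n\ge3$, allowing virtual levels in subsystems of any size. For $n\ge4$ we prove that the discrete spectrum is always finite. For $n=3$ and essential spectrum $[0,\infty)$ we prove that it is finite if $N=4$, which disproves a conjecture of Gridnev. In contrast, for every $N\ge5$ we construct a pair potential for which $N$ identical bosons have essential spectrum $[0,\infty)$ and infinitely many negative eigenvalues. No such potential can be non-positive. We also determine the decay exponent of virtual levels in the presence of critical subsystems.
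\end{abstract}

\section{Introduction}
Three particles in $\R^3$ with short-range interactions can have infinitely many bound states although no pair is bound. This happens when at least two pairs have a resonance at zero energy. The effect was found by V. Efimov \cite{Ef} and proved by D. R. Yafaev \cite{Ya}; variational proofs were given in \cite{OS,Ta}.

In 1973 R. D. Amado and F. C. Greenwood \cite{AG} argued that there is no such effect for $N\ge4$ bosons. The first proof of a statement of this kind is due to D. K. Gridnev \cite{Gr}. It was extended by S. Barth, A. Bitter and S. Vugalter \cite{BBV} to all dimensions $n\ge3$ and to a wide class of potentials. They showed that a virtual level of $N\ge3$ particles is an eigenvalue, and that the eigenfunction satisfies $(1+|x|)^{\alpha-1}\varphi_0\in L^2$ for $\alpha<\frac{n(N-1)-2}{2}$. From this they deduced that the discrete spectrum is finite for $N\ge4$. The asymptotics of $\varphi_0$ were then studied in \cite{BB2}.

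These results assume more than that the essential spectrum is $[0,\infty)$. The decay estimates exclude virtual levels in all proper subsystems, and the finiteness theorems exclude them in all subsystems of at most $N-2$ particles. Gridnev asked whether this hypothesis can be dropped. He conjectured that it cannot for $N=4$: a resonant pair $\{1,2\}$ and critical triples $\{1,2,3\}$, $\{1,2,4\}$ should produce a ``true'' four-body Efimov effect \cite[Conjecture 1]{Gr}. He also left open the case of $N\ge5$ identical bosons, even for non-positive potentials.

Some other results are related to this question. A theorem of S. Vugalter and G. Zhislin, reproved in \cite[Section II]{Gr}, gives finiteness if the particles can be split into two groups such that no proper subsystem meeting both groups has a virtual level. Three particles in dimension $n\ge4$ were treated in \cite{BB1}. An Efimov effect for three clusters was studied by X. P. Wang \cite{Wa}; see, however, the comment \cite{Gr2}. Recently J. Rau and M. R. Schulz \cite{RS} proved an Efimov effect for four particles in dimension two with three-body forces.

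In this paper we answer Gridnev's questions. Theorems \ref{thm:finite} and \ref{thm:efimov}, together with the three-body effect, give the following classification for $n\ge3$ and $N\ge3$.
\begin{quote}
\emph{A system with short-range pair potentials, essential spectrum $[0,\infty)$ and infinitely many negative eigenvalues exists if and only if $n=3$ and $N\neq4$.}
\end{quote}
For $n\ge4$ we prove finiteness wherever the essential spectrum starts and with no condition on the subsystems. The examples for $N\ge5$ consist of identical bosons, and we show that for identical particles with a non-positive potential the prediction of Amado and Greenwood is correct for all $N\ge4$. We also extend the decay estimate of \cite{BBV} to systems with critical subsystems. The number $n(N-1)$ is replaced by an effective dimension $D$, and the resulting exponent is sharp. We do not treat fermions, and for $n=3$ we do not decide every individual system.

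Like \cite{BBV}, we use Agmon's method \cite{Ag} and the localization technique of \cite{VZ}. The main new point is that the error of localizing around a subsystem can be absorbed as soon as the Hardy constant of that subsystem at infinity is at least one. No eigenfunction and no assumption on smaller subsystems is needed. This makes an induction on $N$ possible.

The paper is organized as follows. Section 2 contains general facts on operators satisfying a Hardy inequality at infinity. In Section 3 we prove such an inequality for $N$-body operators and derive the decay of virtual levels. Section 4 contains the finiteness results and Section 5 the examples. Three technical lemmas are proved in the Appendix.

\section{Zero-energy solutions and the Hardy constant at infinity}
All functions are real. We write $\jp x=(1+|x|^2)^{1/2}$, $B_R=\{|x|<R\}$ and $\chi_\ell(x)=\chi(|x|/\ell)$, where $\chi$ is smooth, non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The spectrum is denoted by $\Sp$.

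Let $h=-\Delta+U$ in $L^2(\R^d)$, $d\ge3$, where $|U|$ is form-bounded with relative bound zero. We denote its quadratic form by $h[\psi]$. We say that a form inequality holds \emph{outside} $B_R$ if it holds for all $\psi\in H^1$ vanishing on $B_R$. We will often use the identities
\begin{align}
h[\psi]&=\sum_l h[u_l\psi]-\int\sum_l|\nabla u_l|^2\psi^2\qquad\text{if }\sum_lu_l^2=1,\label{ims}\\
h[w\varphi]&=\int|\nabla w|^2\varphi^2+\langle h\varphi,w^2\varphi\rangle.\label{agmon}
\end{align}

\begin{df}
Let $\lambda(h)$ be the supremum of all $\lambda$ such that $h\ge\lambda|x|^{-2}$ outside some ball. An operator $h\ge0$ is \emph{subcritical} if $h\ge\delta\jp x^{-2}$ for some $\delta>0$, and \emph{critical} otherwise.
\end{df}

The following is a version of \cite[Theorem 2.1 and Lemma A.1]{BBV} in which no part of the kinetic energy has to be spared; compare also \cite{PT}.

\begin{thm}\label{thm:abs}
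Assume that $\lambda(h)>0$.
\begin{enumerate}
\item[\textbf{(i)}] The negative spectrum of $h$ consists of finitely many eigenvalues of finite multiplicity.
\item[\textbf{(ii)}] If $h\ge0$ is critical, then up to a factor there is exactly one non-zero solution $\varphi\in H^1_{\rm loc}$ of $h\varphi=0$ with $\jp x^{-1}\varphi\in L^2$. This \emph{ground state} can be chosen positive a.e., and
\begin{gather}
\jp x^{\alpha-1}\varphi\in L^2\quad\text{for }0\le\alpha<\sqrt{\lambda(h)},\label{decay}\\
h[\psi]\ge\delta\min_{z\in\R}\|\jp x^{-1}(\psi-z\varphi)\|^2\quad\text{for some $\delta>0$ and all }\psi\in H^1.\label{gap}
\end{gather}
\end{enumerate}
\end{thm}
\begin{proof}
Cutting at a large radius by \eqref{ims}, we find $K,R,\delta>0$ with
\[
\|\psi\|_*^2:=h[\psi]+K\|\psi\|^2_{L^2(B_R)}\ge\delta\|\jp x^{-1}\psi\|^2 .
\]
If $u_1^2+u_2^2=1$ is a smooth partition with $u_1\in C_0^\infty$, then \eqref{ims} gives $\|u_1\psi\|_*\lesssim\|\psi\|_*$ and hence $\|u_1\psi\|_{H^1}\lesssim\|\psi\|_*$. So the completion $\mathcal H$ of $H^1$ in this norm is a space of $H^1_{\rm loc}$ functions. By Rellich's theorem the form $h$ is represented on $\mathcal H$ by the identity minus a compact operator. This proves \textbf{(i)}.

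Let $h\ge0$ and let $\mathcal K\subset\mathcal H$ be the kernel of the form. Then $h[\psi]\gtrsim\mathrm{dist}_*(\psi,\mathcal K)^2$, so $\mathcal K\ne\{0\}$ if $h$ is critical. Elements of $\mathcal K$ are solutions with $\jp x^{-1}\varphi\in L^2$. Conversely, for such a solution \eqref{agmon} gives $h[\chi_\ell|\varphi|]=h[\chi_\ell\varphi]\to0$. Taking weak limits we see that $\varphi$, $|\varphi|$ and thus $\varphi_\pm$ belong to $\mathcal K$. Testing the equation for $\varphi_\pm$ with $\eta^2/(\varphi_\pm+\eps)$, $\eta\in C_0^\infty$, bounds $\nabla\log(1+\varphi_\pm/\eps)$ in $L^2_{\rm loc}$ uniformly in $\eps$. By Poincar\'e's inequality $\varphi_\pm$ is either zero or positive a.e. Hence $\dim\mathcal K=1$, and \eqref{gap} follows.

Finally, let $h\ge\lambda|x|^{-2}$ outside $B_R$ with $\lambda>\alpha^2$, and put $w=(1-\chi_R)(|x|^{-1}+M^{-1})^{-\alpha}$. Applying \eqref{agmon} with $w\chi_\ell$ and letting $\ell\to\infty$ shows that $(\lambda-\alpha^2)\||x|^{-1}w\varphi\|^2$ is bounded uniformly in $M$. This gives \eqref{decay}.
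\end{proof}

The next lemma is the basis of our induction. If $\lambda(h)\ge1$, it applies with every $J$.

\begin{lem}\label{lem:key}
Let $J\ge2$ be an integer. Assume that $h\ge0$ and that $h\ge(1-J^{-1})^2|x|^{-2}$ outside $B_R$. Then
\[
h\ge\tfrac14|x|^{-2}\one_{\{|x|\ge L\}}-64J^{-1}L^{-2}\qquad\text{for all }L\ge2^JR.
\]
\end{lem}
\begin{proof}
Put $\alpha=1-J^{-1}$, $r=|x|$ and $\ell=2^{-j}L$ with $1\le j\le J$. Let $\vartheta(r)$ be the continuous function which vanishes on $[0,\ell]$, is linear on $[\ell,2\ell]$, equals $2\arctan((r/L)^\alpha)$ on $[2\ell,L]$ and equals $\frac\pi2$ on $[L,\infty)$. By \eqref{ims} for the partition $\cos\vartheta,\sin\vartheta$ we have
\[
h\ge\alpha^2r^{-2}\sin^2\vartheta-(\vartheta')^2 .
\]
The right-hand side vanishes on $[2\ell,L]$. On $[\ell,2\ell]$ we have $\vartheta'\le4\cdot2^{(j-1)(1-\alpha)}L^{-1}\le8L^{-1}$. Therefore $h\ge\alpha^2r^{-2}\one_{\{r\ge L\}}-64L^{-2}\one_{\{\ell<r<2\ell\}}$. The $J$ shells are disjoint, and averaging over $j$ completes the proof.
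\end{proof}

To compute Hardy constants of sums of operators we use the following criterion.

\begin{lem}\label{lem:trap}
If $\liminf_{\omega\downarrow0}\omega^{-1}\inf\Sp(h+\omega^2|x|^2)\ge D>2$, then $\lambda(h)\ge\frac14(D-2)^2$.
\end{lem}
\begin{proof}
Let $2<D'<D$ and $\eta\in C_0^\infty(0,\infty)$ with $\int\eta^2\dd s/s=1$. The functions $\eta(\omega|x|^2)$ form a continuous partition of unity with respect to $\dd\omega/\omega$. If $\psi$ vanishes on a large ball, only small $\omega$ contribute. Using $h\ge D'\omega-\omega^2|x|^2$ for these, we get
\[
h[\psi]\ge\||x|^{-1}\psi\|^2\int_0^\infty\big((D's-s^2)\eta^2-4s^2(\eta')^2\big)\frac{\dd s}{s}.
\]
Let $\eta^2$ approximate $s^\beta e^{-s}/\Gamma(\beta)$ with $\beta=\frac12(D'-2)$. The integral then tends to $D'\beta-(\beta^2+\beta)-\beta=\beta^2$.
\end{proof}

\section{Virtual levels of $N$-body Schr\"odinger operators}
We consider $N\ge2$ particles in $\R^n$, $n\ge3$, with masses $m_i>0$. The pair potentials satisfy
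\begin{equation}\label{pot}
V_{ij}\in L^{n/2}_{\rm loc}(\R^n),\qquad\lim_{|x|\to\infty}V_{ij}(x)=0,\qquad\liminf_{|x|\to\infty}|x|^2V_{ij}(x)\ge0.
\end{equation}
This class contains that of \cite{BBV}. We call the potentials \emph{short-range} if in addition $V_{ij}(x)=O(|x|^{-2-\nu})$ at infinity for some $\nu>0$. The Hamiltonian of the relative motion is
\[
H=-\Delta+\sum_{i<j}V_{ij}(x_i-x_j)\quad\text{in }L^2(X),\qquad X=\Big\{x\in\R^{nN}:\sum_im_ix_i=0\Big\},
\]
where the norm and the Laplacian on $X$ refer to $|x|^2=\sum_im_i|x_i|^2$.

\subsubsection*{Clusters and partitions}
A cluster is a non-empty set $C\subseteq\{1,\dots,N\}$; it is \emph{proper} if $|C|<N$. Let $q_C$ be the orthogonal projection of $x$ on the space of relative positions within $C$. Then $|q_C|$ is comparable to $\max_{i,j\in C}|x_i-x_j|$. Let $H_C$ be the Hamiltonian of the subsystem $C$, acting in the variable $q_C$, and put
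\[
E_C=\inf\Sp(H_C),\qquad h_C=H_C-E_C,
\]
with $H_C=0$ if $|C|=1$. For a family $\A$ of disjoint clusters let $q(\A)=\sum_{C\in\A}q_C$. For a partition $Z$ into $|Z|$ clusters, the variable $\xi(Z)=x-q(Z)$ ranges over a space of dimension $n(|Z|-1)$. With $E(Z)=\sum_{C\in Z}E_C$ and the intercluster interaction $I(Z)$ we have
\begin{equation}\label{split}
H=\sum_{C\in Z}h_C+E(Z)-\Delta_{\xi(Z)}+I(Z).
\end{equation}
By the HVZ theorem, $\Sp_{\rm ess}(H)=[\Sigma,\infty)$ with $\Sigma=\min_{|Z|\ge2}E(Z)$.

\begin{df}\label{df:res}
A cluster $C$ is \emph{critical} if $|C|=1$ or $h_C$ is critical, and subcritical otherwise. A critical cluster with $|C|\ge2$ is \emph{resonant} if $\lambda(h_C)<1$. A \emph{threshold partition} is a partition $Z$ into critical clusters with $|Z|\ge2$ and $E(Z)=\Sigma$. The \emph{effective dimension} $D$ of the system is the minimum of
\[
D(Z)=n(|Z|-1)+\#\{C\in Z:\ C\text{ is resonant}\}
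\]
over all threshold partitions. We say that $H$ has a \emph{virtual level} if $H-\Sigma$ is non-negative and critical.
\end{df}

Threshold partitions exist. Indeed, if $C$ is subcritical, then $E_C$ is not an eigenvalue, so by the HVZ theorem $C$ can be split without changing $E(Z)$. We will use the following condition.
\begin{enumerate}
\item[\textbf{(R)}] Either no proper cluster is resonant, or $n=3$, the potentials are short-range and the resonant proper clusters are pairwise disjoint pairs.
\end{enumerate}
The main results of this section are the following two theorems.

\begin{thm}\label{thm:hardy}
Assume \eqref{pot}.
\begin{enumerate}
\item[\textbf{(i)}] If there is a partition $Y$ with $|Y|\ge2$ such that every resonant proper cluster is contained in a cluster of $Y$, then $\lambda(H-\Sigma)\ge\frac14(n-2)^2$.
\item[\textbf{(ii)}] If $n\ge4$, then no cluster is resonant. In particular, \textbf{(R)} holds.
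\item[\textbf{(iii)}] If \textbf{(R)} holds, then $\lambda(H-\Sigma)\ge\frac14(D-2)^2$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:decay}
Assume \eqref{pot} and \textbf{(R)}, and let $H$ have a virtual level.
\begin{enumerate}
\item[\textbf{(i)}] The ground state $\varphi_0$ of $H-\Sigma$ satisfies $\jp x^{\alpha-1}\varphi_0\in L^2(X)$ for all $0\le\alpha<\frac{D-2}2$.
\item[\textbf{(ii)}] If the potentials are bounded and short-range, this exponent is sharp:
\[
\int_{L<|x|<2L}\varphi_0^2\dd x=L^{4-D+o(1)}\qquad\text{as }L\to\infty.
\]
\end{enumerate}
\end{thm}

\begin{rem}
\begin{enumerate}
\item[\textbf{(i)}] In \cite[Theorem 4.4]{BBV} all clusters with $1<|C|<N$ are subcritical. Then $D=n(N-1)$ and we recover the exponent found there.
\item[\textbf{(ii)}] Under \textbf{(R)} a virtual level is an eigenvalue if $D\ge5$. So for $n\ge5$ it is always an eigenvalue. For $n=3$ and bounded short-range potentials it is not an eigenvalue if $D=3$, and Section 5 shows that this occurs for every $N\ge4$.
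\end{enumerate}
\end{rem}

\subsection*{Proof of Theorem \ref{thm:hardy}}
Fix a partition $Y$ with $|Y|\ge2$. Call a cluster \emph{crossing} if it is not contained in a cluster of $Y$. Let $\mathfrak A$ be the set of all families of disjoint proper crossing clusters, the empty family included. For $\A\in\mathfrak A$ let $Z(\A)$ be the partition consisting of the members of $\A$ and the non-empty sets $B\setminus\bigcup\A$, $B\in Y$. Note that $|Z(\A)|\ge2$.

We need two lemmas, which are proved in the Appendix. The first is a variant of \cite[Lemma 5.1]{VZ} and of the cone construction in \cite[Appendix B]{BBV}.

\begin{lem}\label{lem:loc}
For $\eps,\kappa>0$ there are $\kappa'>0$ and functions $u_\A\ge0$, $\A\in\mathfrak A$, homogeneous of degree zero and Lipschitz on the unit sphere, with $\sum u_\A^2=1$ and the following properties.
\begin{enumerate}
\item[\textbf{(i)}] On $\supp u_\A$ we have $|q(\A)|\le\kappa|x|$, and $|x_i-x_j|\ge\kappa'|x|$ whenever $i,j$ lie in different clusters of $Z(\A)$.
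\item[\textbf{(ii)}] $\sum_\A|\nabla u_\A|^2\le\eps|x|^{-2}+\eps\sum_{\A\ne\emptyset}u_\A^2\,|q(\A)|^{-2}\one_{\{|q(\A)|\ge\kappa'|x|\}}$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:pair}
Let $n=3$ and let $C$ be a pair with a short-range potential. Then $C$ is resonant if and only if it is critical and $E_C=0$. In this case $\lambda(h_C)=\frac14$, the ground state can be normalized so that $|q|\varphi(q)\to1$ at infinity, and $h_C+\omega^2|q|^2\ge(1-o(1))\omega$ as $\omega\downarrow0$.
\end{lem}

Let $Y$ be as in \textbf{(i)}, so that no proper crossing cluster $C$ is resonant. Then $C$ is subcritical or $\lambda(h_C)\ge1$. By Lemma \ref{lem:key} there is $\delta>0$ such that in both cases, for every $\eps'>0$,
\begin{equation}\label{T}
h_C\ge\delta|q_C|^{-2}\one_{\{|q_C|\ge L\}}-\eps'L^{-2}\qquad\text{for all sufficiently large }L.
\end{equation}
We also take $\delta$ so small that $h_C\ge\delta\jp{q_C}^{-2}$ for all subcritical $C$.

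Apply Lemma \ref{lem:loc} with $\eps\le\delta/2$ and $\kappa\le\frac12$, and let $\psi$ vanish on $B_R$. For $C\in\A$ put $\zeta_C=x-q_C$, so that $|x|/2\le|\zeta_C|\le|x|$ on $\supp u_\A$. With $L_C=\kappa'|\zeta_C|/N$ we have
\[
|q(\A)|^{-2}\one_{\{|q(\A)|\ge\kappa'|x|\}}\le\sum_{C\in\A}|q_C|^{-2}\one_{\{|q_C|\ge L_C\}} .
\]
We apply \eqref{T} to $u_\A\psi$ at fixed $\zeta_C$, with $L=L_C$. Since $\eps'$ may be chosen after $\kappa'$, for large $R$ we obtain
\[
\eps\int_{|q(\A)|\ge\kappa'|x|}|q(\A)|^{-2}(u_\A\psi)^2\le\frac12\sum_{C\in\A}h_C[u_\A\psi]+\eps\||x|^{-1}u_\A\psi\|^2 .
\]
By \eqref{pot} and Lemma \ref{lem:loc} \textbf{(i)} we also have $I(Z(\A))\ge-\eps|x|^{-2}$ on $\supp u_\A\psi$ for large $R$. Writing $Z=Z(\A)$, we conclude from \eqref{ims} and \eqref{split} that
\begin{equation}\label{main}
(H-\Sigma)[\psi]+3\eps\||x|^{-1}\psi\|^2\ge\sum_{\A\in\mathfrak A}\Big(\frac12\sum_{C\in\A}h_C+\sum_{B\in Z\setminus\A}h_B-\Delta_{\xi(Z)}+E(Z)-\Sigma\Big)[u_\A\psi].
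\end{equation}
Each operator on the right is at least $-\Delta_{\xi(Z)}\ge\frac14(n-2)^2|x|^{-2}$, by Hardy's inequality. This proves \textbf{(i)}.

Statement \textbf{(ii)} follows by induction on $|C|$. If no smaller cluster is resonant, we apply \textbf{(i)} to the subsystem $C$ and its partition into single particles. This gives $\lambda(h_C)\ge\frac14(n-2)^2\ge1$.

For \textbf{(iii)} let $Y$ consist of the resonant proper pairs and the remaining single particles. We estimate the terms in \eqref{main} for large $R$. If $E(Z)>\Sigma$, the operator exceeds any given multiple of $|x|^{-2}$. If some $C\in\A$ is subcritical, then on $\supp u_\A\psi$
\begin{equation}\label{narrow}
\tfrac12h_C\ge\tfrac12\delta\jp{q_C}^{-2}\ge\tfrac14\delta\kappa^{-2}|x|^{-2},
\end{equation}
which suffices for small $\kappa$. In the remaining case $Z$ is a threshold partition, and its resonant clusters are the pairs in $Z\setminus\A$. The operator $K=\sum_{B\in Z\setminus\A}h_B-\Delta_{\xi(Z)}$ acts in the variable $\zeta=x-q(\A)$. Lemma \ref{lem:pair} and the harmonic oscillator in $\xi(Z)$ give $K+\omega^2|\zeta|^2\ge(D(Z)-o(1))\omega$. Hence $\lambda(K)\ge\frac14(D-2)^2$ by Lemma \ref{lem:trap}. Since $|x|/2\le|\zeta|\le|x|$, this completes the proof. \qed

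\begin{rem}
If the $V_{ij}$ vanish outside a fixed ball, then the radius $R$ in \eqref{main} and \eqref{narrow} depends on the potentials only through $\delta$ and through how large $L$ must be in \eqref{T}. We will use this uniformity in Section 5.
\end{rem}

\subsection*{Proof of Theorem \ref{thm:decay}}
Statement \textbf{(i)} follows from Theorems \ref{thm:abs} and \ref{thm:hardy}, and it implies the upper bound in \textbf{(ii)}. For the lower bound we construct a subsolution of controlled growth.

Let $Z$ be a threshold partition with $D(Z)=D$, and let $\Phi(q(Z))$ be the product of the ground states of its clusters. They exist by Theorem \ref{thm:abs}. By \eqref{decay} for the non-resonant clusters and Lemma \ref{lem:pair} for the resonant ones,
\begin{equation}\label{vol}
\int_{B_L}\Phi^2\dd x\le L^{D+o(1)} .
\end{equation}
Write $h=H-\Sigma=h_0+I$ with $I=I(Z)$, and let $I^+$ be the sum of the positive parts of the potentials in $I$. Put
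\[
w=\int_0^\infty e^{-th_0}(I^+\Phi)\dd t .
\]
As $\Phi$ is a positive solution, $\exp(-t\sum_{C\in Z}h_C)\Phi\le\Phi$. Hence the integrand is at most $\Phi\,\|e^{t\Delta_\xi}I^+\|_\infty$. Each potential lies in $L^p\cap L^\infty$ for some $1\le p<n/2$, and for fixed $q(Z)$ its argument is a surjective affine function of $\xi$. Thus $\|e^{t\Delta_\xi}I^+\|_\infty\lesssim(1+t)^{-n/(2p)}$. It follows that $0\le w\lesssim\Phi$ and $h_0w=I^+\Phi$. By dominated convergence, $w\to0$ if $q(Z)$ is fixed and $\xi\to\infty$ along a ray on which all clusters separate.

Therefore $u=(\Phi-w)_+$ is not zero. Since $h(\Phi-w)=(I-I^+)(\Phi-w)-I^+w$, Kato's inequality shows that $\mu=-hu$ is a measure with $\mu\ge(I^+-I)u\ge0$. If $\mu=0$, then $u>0$ everywhere by the strong maximum principle, so $I=I^+\ge0$ and $h\ge-\Delta_\xi$. This is impossible because $h$ is critical. Hence $\mu\neq0$.

The function $f=u/\varphi_0$ is locally Lipschitz, and $\int\varphi_0^2\nabla f\cdot\nabla\eta=-\int\eta\varphi_0\dd\mu$ for all compactly supported Lipschitz functions $\eta$. The choice $\eta=\chi_{2L}^2f$ gives
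\[
\int_{B_{2L}}\varphi_0^2|\nabla f|^2\le4\int|\nabla\chi_{2L}|^2u^2\lesssim L^{-2}\int_{B_{4L}}\Phi^2 .
\]
The choice $\eta=\chi_L$ then gives, for large $L$,
\[
1\lesssim\int\chi_L\varphi_0\dd\mu\lesssim L^{-2}\|\varphi_0\|_{L^2(B_{2L}\setminus B_L)}\|\Phi\|_{L^2(B_{4L})} .
\]
Together with \eqref{vol} this proves the lower bound. \qed

\section{Absence of the Efimov effect}
\begin{thm}\label{thm:finite}
Assume \eqref{pot}. The discrete spectrum of $H$ is finite in each of the following cases.
\begin{enumerate}
\item[\textbf{(i)}] $n\ge4$.
\item[\textbf{(ii)}] $n=3$, and the particles can be split into two non-empty groups such that no resonant proper cluster meets both groups.
\item[\textbf{(iii)}] $n=3$, $N=4$, $\Sigma=0$, and the potentials are short-range.
\item[\textbf{(iv)}] $n=3$, $N\ge4$, $\Sigma=0$, all masses are equal, and $V_{ij}=V\le0$ is even and short-range.
\end{enumerate}
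\end{thm}
\begin{rem}
\begin{enumerate}
\item[\textbf{(i)}] Statements \textbf{(i)} and \textbf{(ii)} contain \cite[Theorem 5.1]{BBV}. Under its assumptions the clusters with $1<|C|\le N-2$ are subcritical. Those with $|C|=N-1$ then have effective dimension $n(N-2)\ge6$, so they are not resonant.
\item[\textbf{(ii)}] The systems in \cite[Conjecture 1]{Gr} have $N=4$, $\Sigma=0$ and bounded potentials of finite range. By \textbf{(iii)} the conjecture is false.
\end{enumerate}
\end{rem}

We will use the three-body Efimov effect \cite{Ya,Ta} in the following form. A proof for our class of potentials is included at the end of Section 5.

\begin{lem}\label{lem:three}
Let $n=N=3$ and let the potentials be short-range. If two pairs are resonant, then $\inf\Sp(H)<0$.
\end{lem}

\subsection*{Proof of Theorem \ref{thm:finite}}
Statements \textbf{(i)} and \textbf{(ii)} follow from Theorem \ref{thm:hardy} and Theorem \ref{thm:abs} \textbf{(i)}. In the other two cases $E_C=0$ for all proper clusters. Hence all critical pairs are resonant, and by Lemma \ref{lem:three} they are pairwise disjoint.

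In case \textbf{(iii)} every triple therefore satisfies \textbf{(R)}. Its threshold partitions consist of three single particles, with $D(Z)=6$, or of a resonant pair and a particle, with $D(Z)=4$. By Theorem \ref{thm:hardy} \textbf{(iii)} no triple is resonant. So the whole system satisfies \textbf{(R)} and $\lambda(H)\ge\frac14$.

In case \textbf{(iv)} write $H_j$ for the Hamiltonian of $j$ particles. We show that $H_j$ is subcritical for $2\le j\le N-2$; then \textbf{(ii)} applies as in the remark above. Otherwise let $k\le N-2$ be minimal with $H_k$ critical. Then $k\ge3$, because critical pairs are disjoint. By Theorem \ref{thm:decay}, $H_k$ has a normalized zero-energy eigenfunction $\varphi>0$.

We add a particle as a conditionally independent copy of the last one, a familiar device from probability. Let $\mathcal E_j$ be the energy form on $\R^{3j}$, with the center of mass not removed. Let $\psi$ be the product of $\varphi$ and a normalized Gaussian in the center of mass. With $y=(x_1,\dots,x_{k-1})$ put
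\[
\varrho(y)^2=\int\psi(y,x_k)^2\dd x_k,\qquad\Psi=\frac{\psi(y,x_k)\psi(y,x_{k+1})}{\varrho(y)} .
\]
Under the probability density $\Psi^2$ both $(y,x_k)$ and $(y,x_{k+1})$ have density $\psi^2$. Given $y$, the vectors $\nabla_y\log\psi(y,x_k)$ and $\nabla_y\log\psi(y,x_{k+1})$ are independent with mean $\nabla\log\varrho$. Hence $\|\nabla_y\Psi\|^2=2\|\nabla_y\psi\|^2-\|\nabla\varrho\|^2$, and
\[
\mathcal E_{k+1}[\Psi]=2\mathcal E_k[\psi]-\mathcal E_{k-1}[\varrho]+\int V(x_k-x_{k+1})\Psi^2 .
\]
The last term is non-positive. As $H_{k-1}$ is subcritical, $\mathcal E_{k-1}[\varrho]\ge\delta\int\jp{q_{\{1,\dots,k-1\}}}^{-2}\varphi^2>0$, and this bound does not depend on the Gaussian. As the Gaussian spreads, $\mathcal E_k[\psi]\to0$. Thus $\inf\Sp(H_{k+1})<0$, which contradicts $\Sigma=0$. \qed

\section{The Efimov effect for $N\ge5$ bosons in dimension three}
In this section $n=3$, and $H_j$ is the Hamiltonian of $j$ particles of mass one with a common pair potential $V$.

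\begin{thm}\label{thm:efimov}
For every $N\ge5$ there is a bounded, even, compactly supported potential $V$ such that $\Sp_{\rm ess}(H_N)=[0,\infty)$ and $H_N$ has infinitely many negative eigenvalues with permutation symmetric eigenfunctions.
\end{thm}
\begin{rem}
By Theorem \ref{thm:finite} \textbf{(iv)} such a potential must change sign. The one we construct is not radial.
\end{rem}

Put $k=N-2$. We tune $V$ so that both $H_k$ and $H_{k+1}$ are critical. Then $k$ particles form a bound state at zero energy, which is in resonance with each of the two other particles.

\subsection{Construction of the potential}
\begin{lem}\label{lem:pot}
For every $k\ge3$ there is a bounded, even, compactly supported $V$ such that $H_j$ is non-negative and subcritical for $2\le j<k$, while $H_k$ and $H_{k+1}$ are non-negative and critical. Moreover, $H_k\ge-\eps\Delta$ outside a ball for some $\eps>0$.
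\end{lem}
\begin{proof}
Fix a unit vector $e$ and let $s(x)$ be the minimum of $\frac14$ and the distance from $x$ to $\{\pm e,\dots,\pm ke\}$. Put
\[
\tilde V(x)=\omega^2s(x)^2-g\omega+t\omega\one_{\{|x|>k-1/2\}},\qquad V=\tilde V\one_{\{|x|\le k(k+2)\}} .
\]
For $2\le j\le k+1$ let
\[
e_j=\binom j2\Big(\frac6{\sqrt j}-g\Big)+t\,\delta_{j,k+1}.
\]
Choose $g_\pm$ with $\frac6{\sqrt{k+1}}<g_-<\frac6{\sqrt k}<g_+<\frac6{\sqrt{k-1}}$, and $T>0$ such that $e_{k+1}>0$ for $g=g_+$, $t=T$. We let $(g,t)$ vary in $P=[g_-,g_+]\times[0,2T]$ and take $\omega$ large. All constants below are independent of $\omega$, $g$ and $t$.

\emph{Step 1: the wells.} On the configuration space of $j$ particles the function $\sum_{i<l}s(x_i-x_l)^2$ has finitely many zeros $x^*$. At each of them the particles occupy distinct points of a translate of $\{0,e,\dots,ke\}$. Near $x^*$ the function equals $j|x-x^*|^2$, and away from the zeros it is bounded below by a positive constant. The oscillator $-\Delta+\omega^2j|x|^2$ in dimension $3(j-1)$ has ground state energy $3(j-1)\sqrt j\,\omega$. A pair at distance $k$ can be avoided if $j\le k$, and there is exactly one if $j=k+1$. Let $\tilde H_j$ be the operator with potential $\tilde V$. Localization around the zeros and cut-off Gaussians give
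\begin{equation}\label{semi}
\tilde H_j\ge\omega e_j-O(1),\qquad\inf\Sp(H_j)\le\omega e_j+O(1).
\end{equation}

\emph{Step 2: a global lower bound.} Assume that $H_i\ge0$ for $i<j$ and that $e_j$ is bounded below by a positive constant. Take a smooth partition $v_1^2+v_2^2=1$ on $\R^3$ with $v_1=1$ for $|x|\le k+1$ and $v_1=0$ for $|x|\ge k+2$. For a graph $\Gamma$ on the $j$ particles, let $u_\Gamma$ be the product of $v_1(x_i-x_l)$ over its edges and $v_2(x_i-x_l)$ over the other pairs. Then $\sum u_\Gamma^2=1$. Since $V\ge\frac1{16}\omega^2\one_{\{k+1\le|x|\le k+2\}}-g\omega$, the localization error is at most $O(\omega^{-2})(H_j+O(\omega))$.

If $\Gamma$ is connected, all distances on $\supp u_\Gamma$ are at most $k(k+2)$, so there $H_j=\tilde H_j\ge1$. If $\Gamma$ is not connected, the interaction between its components is non-negative, so there $H_j\ge-\Delta_\xi\ge\frac14|x|^{-2}$. Hence
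\begin{equation}\label{almost}
H_j\ge\tfrac15\jp x^{-2}-O(\omega^{-1}).
\end{equation}

\emph{Step 3: positivity.} We use the following observation.
\begin{enumerate}
\item[\textbf{(G)}] For $\delta,R>0$ there is $\beta>0$ with this property: if $h\ge\delta\jp x^{-2}$ outside $B_R$ and $h\ge\delta\jp x^{-2}-\beta$ everywhere, then $h\ge\frac\delta2\jp x^{-2}$.
\end{enumerate}
To see this, apply \eqref{ims} with $\cos\vartheta$ and $\sin\vartheta$, where $\vartheta(|x|)$ increases from $0$ to $\frac\pi2$ on an interval $[R,R']$ and $(\vartheta')^2\le\frac\delta4\jp x^{-2}$. One can take $\beta=\frac\delta4\jp{R'}^{-2}$.

By the remark after the proof of Theorem \ref{thm:hardy}, uniform subcriticality of all $H_i$, $i<j$, gives $H_j\ge\frac15|x|^{-2}$ outside a fixed ball. By induction on $j$, using \eqref{almost} and \textbf{(G)}, we get $H_j\ge\frac1{10}\jp x^{-2}$ on $P$ for all $j<k$. As $H_k$ has effective dimension $3(k-1)\ge6$, the same remark gives
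\begin{equation}\label{outk}
H_k\ge|x|^{-2}\quad\text{outside a fixed ball.}
\end{equation}
Whenever $H_k\ge0$, Lemma \ref{lem:key} now gives \eqref{T} for $H_k$ with uniform constants. Therefore
\begin{equation}\label{outk1}
H_k\ge0\quad\Longrightarrow\quad H_{k+1}\ge\tfrac15|x|^{-2}\quad\text{outside a fixed ball.}
\end{equation}
Combining \eqref{semi}--\eqref{outk1} with \textbf{(G)} we find the following for all large $\omega$. We have $H_k\ge0$ if $g=g_-$ and $H_k\not\ge0$ if $g=g_+$. We have $H_{k+1}\not\ge0$ if $t=0$. Finally, $H_{k+1}\ge0$ if $t=T$ and $H_k\ge0$.

\emph{Step 4: tuning.} Fix a large $\omega$. For $0\le t\le T$ let $g(t)\in[g_-,g_+)$ be the largest $g$ with $H_k\ge0$. The potential increases with $t$, and it decreases if $g$ and $t$ are increased by the same amount. So $g(t)$ is Lipschitz. Let $t_*$ be the smallest $t$ such that $H_{k+1}\ge0$ at $(g(t),t)$. Then $0<t_*\le T$. We take $V$ at $(g(t_*),t_*)$.

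If $H_k$ were subcritical, then by \eqref{outk} and \textbf{(G)} it would stay non-negative for slightly larger $g$. If $H_{k+1}$ were subcritical, then by \eqref{outk1} and \textbf{(G)} it would stay non-negative at $(g(t),t)$ for slightly smaller $t$. So both are critical. Finally, $(1+\eps)V$ is the potential with parameters $\sqrt{1+\eps}\,(\omega,g,t)$, which are admissible for small $\eps$. Applying \eqref{outk} to it gives the last assertion.
\end{proof}

\subsection{Asymptotics of the resonance}
Fix $V$ as in Lemma \ref{lem:pot}. Let $\varphi>0$ and $\phi>0$ be the ground states of $H_k$ and $H_{k+1}$. By uniqueness they are permutation symmetric. The effective dimensions are $3(k-1)$ and $3$. Theorem \ref{thm:decay} gives
\begin{equation}\label{moments}
\jp q^{\alpha-1}\varphi,\ \jp q^\alpha\nabla\varphi\in L^2\quad(\alpha<2),\qquad\jp x^{-\beta}\phi\in L^2\quad(\beta>\tfrac12).
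\end{equation}
The gradient bound comes from \eqref{agmon} and the last assertion of Lemma \ref{lem:pot}. We normalize $\|\varphi\|=1$ and note that $\|H_k(\chi_\ell\varphi)\|=o(\ell^{-2})$.

For a particle $a\in\{1,\dots,k+1\}$ let $A$ be the cluster of the others and $x_A$ its center of mass. We use the orthogonal coordinates $q_a=q_A$ and $r_a=\sqrt{k/(k+1)}\,(x_a-x_A)$.

\begin{lem}\label{lem:asym}
There are $\kappa_0>0$ and functions $0\le\theta_a\le1$ with disjoint supports, where $\theta_a=1$ if $|q_a|\le\kappa_0|x|$ and $|x|$ is large, such that after multiplying $\phi$ by a positive constant
\[
\Big\|\phi-\sum_a\theta_a\frac{\varphi(q_a)}{|r_a|}\Big\|^2_{L^2(B_L)}=O(L^{1/2}).
\]
\end{lem}
\begin{proof}
\emph{Step 1: the projection on $\varphi$.} We drop the index $a$ and let $W$ be the interaction between $a$ and $A$. Put $F(r)=\int\varphi\phi\dd q$ and $\sigma(r)=-\int W\varphi\phi\dd q$. On $\supp W$ we have $\jp x\lesssim\jp q$, and $\int|W|\dd r$ is bounded uniformly in $q$. By \eqref{moments},
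\[
\int\jp r^{1/4}|\sigma|\dd r\lesssim\Big(\int|W|\jp q^{8/5}\varphi^2\dd x\Big)^{1/2}\Big(\int\jp x^{-11/10}\phi^2\dd x\Big)^{1/2}<\infty .
\]
Also $F(r)\lesssim\jp r^{4/5}\|\jp x^{-4/5}\phi\|_{L^2(\dd q)}$, so $\jp r^{-4/5}F\in L^2(\R^3)$. Testing $H_{k+1}\phi=0$ with $\chi_\ell(q)\varphi(q)\eta(r)$ and letting $\ell\to\infty$ gives $-\Delta F=\sigma$. The function $F-(4\pi|r|)^{-1}*\sigma$ is harmonic and lies in the same weighted space, so it vanishes by the mean value property. By scaling, the $L^2(\dd r)$ norm of $|r|^{-1/4}(|r-y|^{-1}-|r|^{-1})$ is a constant times $|y|^{1/4}$. With $c=(4\pi)^{-1}\int\sigma$, which does not depend on $a$, we obtain
\begin{equation}\label{F}
|r|^{-1/4}\big(F-c|r|^{-1}\big)\in L^2(\R^3).
\end{equation}

\emph{Step 2: coercivity.} If $f\in H^1$ is supported in $\{|q|\le\ell\}$ and $\ell$ is large, then \eqref{gap} gives $z$ with $\|f-z\varphi\|^2_{L^2(B_\ell)}\lesssim\ell^2H_k[f]$. Taking the scalar product with $\varphi$ to bound $z$, we get
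\begin{equation}\label{poinc}
\|f\|^2\lesssim\ell^2H_k[f]+\langle\varphi,f\rangle^2 .
\end{equation}
Now use \eqref{main} for $H_{k+1}$, with $Y$ the partition into single particles and $\eps,\kappa$ small. The empty family contributes the Hardy constant $\frac14(3k-2)^2>12$. Families with a subcritical cluster are controlled by \eqref{narrow}. There remain the families $\{A\}$; we denote their localization functions by $u_a$ and apply \eqref{poinc} with $\ell=2\kappa|r_a|$. Thus there are $K$ and $R$ such that outside $B_R$
\begin{equation}\label{coerc}
4\||x|^{-1}\psi\|^2\le H_{k+1}[\psi]+K\sum_a\int|r_a|^{-2}\Big(\int\varphi\,u_a\psi\dd q_a\Big)^2\dd r_a .
\end{equation}
By Lemma \ref{lem:loc} \textbf{(i)} all other localization functions vanish on a cone $|q_a|\le2\kappa_0|x|$, so $u_a=1$ there. For large $R$ we have $W=0$ on this cone outside $B_R$. Put $\theta_a=(1-\chi_R)\,\chi\big(|q_a|/(\kappa_0|x|)\big)$.

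\emph{Step 3: the remainder.} Let $\rho=\phi-c\sum_a\theta_a\varphi(q_a)/|r_a|$. Only terms with derivatives of $\theta_a$ appear in $H_{k+1}\rho$. Outside $B_{2R}$ they are supported where $|q_a|$, $|r_a|$ and $|x|$ are comparable, and they are of size $|x|^{-2}|\nabla\varphi|+|x|^{-3}\varphi$. So \eqref{moments} with $\alpha=\frac54$ gives $|x|^{7/4}H_{k+1}\rho\in L^2$.

Let $w=(1-\chi_R)|x|^{3/4}(1+|x|/M)^{-3/2}$. Then $w\rho\in H^1$, and $|\nabla w|\le\frac34w/|x|$ outside $B_{2R}$. With $\Lambda=\||x|^{-1}w\rho\|$, identity \eqref{agmon} gives, uniformly in $M$,
\begin{equation}\label{rem1}
H_{k+1}[w\rho]\le\tfrac9{16}\Lambda^2+O(1+\Lambda).
\end{equation}
For $|r|\ge2R$ both $u_aw$ and $\theta_aw$ differ from $w(0,r)$ by $O\big(|r|^{3/4}(|q|/|x|)^{4/5}\big)$. Hence
\[
\Big|\int\varphi\,u_aw\rho\dd q\Big|\lesssim|r|^{3/4}\Big(\big|F-c|r|^{-1}\big|+\||x|^{-4/5}\phi\|_{L^2(\dd q)}+|r|^{-9/5}\Big).
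\]
The region $|r|<2R$ involves only a bounded set of $x$. By \eqref{F} and \eqref{moments}, the last term in \eqref{coerc} for $\psi=w\rho$ is therefore bounded uniformly in $M$. With \eqref{rem1} we conclude that $\Lambda$ is bounded, so $\jp x^{-1/4}\rho\in L^2$.

If $c=0$, this contradicts Theorem \ref{thm:decay} \textbf{(ii)} with $D=3$. Since $F>0$, \eqref{F} shows that $c>0$. Dividing $\phi$ by $c$ completes the proof.
\end{proof}

\subsection{Trial functions}
Let $0<\tau<1$. On $\R^6$ take orthonormal coordinates $(r_1,\xi_1)\in\R^3\times\R^3$ and put
\[
r_2=\tau r_1+\sqrt{1-\tau^2}\,\xi_1,\qquad\xi_2=\sqrt{1-\tau^2}\,r_1-\tau\xi_1 .
\]
For $\beta>0$ let $\Pi$ be the union of the subspaces $\{r_1=0\}$, $\{r_2=0\}$ and $\{r_1=\beta r_2\}$. The next lemma is a variational form of Efimov's solution of the zero-range model \cite{Ef}. It is proved in the Appendix.

\begin{lem}\label{lem:zero}
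For every small $\delta_0>0$ there are $G_0\in C_0^\infty(\R^6\setminus\Pi)$ and a function $G(|r|,|\xi|)\in C_0^\infty(\R^6\setminus\{0\})$, supported in $\{|r|\le\delta_0|\xi|\}$, such that with $G_i=G(|r_i|,|\xi_i|)$
\[
Q:=\sum_{i=1,2}\int\Big(\frac{|\nabla G_i|^2}{|r_i|^2}-\frac{2G_i\,\Delta G_0}{|r_i|}\Big)+\int|\nabla G_0|^2<0 .
\]
If $\beta=1$, then $G_0$ can be chosen symmetric under $r_1\leftrightarrow r_2$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:efimov}]
By Lemma \ref{lem:pot} and the HVZ theorem, $\Sp_{\rm ess}(H_N)=[0,\infty)$. For a particle $b$ write $x=(y_b,\xi_b)$, where $y_b$ describes the relative positions of the other $k+1$ particles. For a pair $\{a,b\}$ with complement $A$ write $x=(q_A,z)$ with $z\in\R^6$. The variable $z$ carries the coordinates above, with $\tau=\frac1{k+1}$, $\beta=1$ and
\[
r_1=\sqrt{\tfrac k{k+1}}\,(x_a-x_A),\qquad r_2=\sqrt{\tfrac k{k+1}}\,(x_b-x_A).
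\]
Here $y_b=(q_A,r_1)$ and $|\xi_b|=|\xi_1|$. We define the permutation symmetric function
\[
\Psi=\sum_b\Psi_b+\sum_{a<b}\Psi_{ab},\qquad
\Psi_b=\phi(y_b)\,G\Big(\frac{|y_b|}L,\frac{|\xi_b|}L\Big),\qquad
\Psi_{ab}=\frac1L(\chi_{\eps L}\varphi)(q_A)\,G_0\Big(\frac zL\Big).
\]
Choose first $\delta_0$ and then $\eps$ small. On $\supp\Psi_b$ the particle $b$ is at a distance of order $L$ from the others, which are much closer to each other. On $\supp\Psi_{ab}$ the same holds for $a$ and $b$ relative to $A$, and $|x_a-x_b|$ is of order $L$. So the only overlapping supports are those of $\Psi_{ab}$ with $\Psi_a$ and with $\Psi_b$. For large $L$ the separated particles do not interact. All these functions have norm $O(L^2)$.

By Lemma \ref{lem:asym} and dominated convergence, for continuous $f$ with compact support,
\[
\frac1L\int\phi(y)^2f(|y|/L)\dd y\longrightarrow(k+1)\int_{\R^3}|r|^{-2}f(|r|)\dd r .
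\]
Hence \eqref{agmon} gives
\[
H_N[\Psi_b]=(k+1)L^2\int|r_1|^{-2}|\nabla G_1|^2+o(L^2).
\]
Since $\|H_k(\chi_{\eps L}\varphi)\|=o(L^{-2})$, the function $H_N\Psi_{ab}$ equals $-L^{-3}\chi_{\eps L}\varphi\,(\Delta G_0)(z/L)$, which has norm $O(1)$, up to an error of norm $o(1)$. On its support $\theta_a(y_b)=1$ if $\eps$ is small. There, by Lemma \ref{lem:asym}, $\Psi_b$ equals $\varphi(q_A)|r_1|^{-1}G_1(z/L)$ up to an error of norm $o(L^2)$. Therefore
\[
H_N[\Psi_{ab}]=L^2\int|\nabla G_0|^2+o(L^2),\qquad
\langle\Psi_b,H_N\Psi_{ab}\rangle=-L^2\int\frac{G_1\Delta G_0}{|r_1|}+o(L^2),
\]
and likewise for $\Psi_a$ with the index $2$. Since $N(k+1)=2\binom N2$, summation yields
\[
H_N[\Psi]=\binom N2L^2\big(Q+o(1)\big)<0
\]
for large $L$. On $\supp\Psi$ the norm $|x|$ is comparable to $L$. Along a rapidly increasing sequence of values of $L$ we thus get infinitely many symmetric functions with disjoint supports and negative energy. The min-max principle completes the proof.
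\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:three}]
Let $\{1,2\}$ and $\{1,3\}$ be resonant, with ground states $\phi_1,\phi_2$ normalized as in Lemma \ref{lem:pair}. Let $r_1$ and $r_2$ be the normalized Jacobi coordinates proportional to $x_2-x_1$ and $x_3-x_1$. Then $\tau^2=\frac{m_2m_3}{(m_1+m_2)(m_1+m_3)}$, and we choose $\beta$ so that $\{r_1=\beta r_2\}=\{x_2=x_3\}$. Put
\[
\Psi=\phi_1(r_1)G_1(x/L)+\phi_2(r_2)G_2(x/L)+L^{-1}G_0(x/L).
\]
On the support of each term the potentials between separated particles are $o(L^{-2})$. The computation above gives $H[\Psi]=L^2(Q+o(1))<0$.
\end{proof}

\appendix
\section{}
\begin{proof}[Proof of Lemma \ref{lem:loc}]
Enumerate $\mathfrak A$ as $\A_1,\dots,\A_m=\emptyset$ so that $\sum_{C\in\A_l}(|C|-1)$ is non-increasing. Let $\A_0=\{\{1,\dots,N\}\}$, so that $q(\A_0)=x$.

Suppose $i,j$ lie in different clusters of $Z(\A_l)$. Unite $\{i,j\}$ with the members of $\A_l$ that meet it. The resulting cluster is crossing, so we obtain a family $\A_{l'}$ with $l'<l$. With a constant $c_0\ge1$ depending only on the masses,
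\begin{equation}\label{merge}
|q(\A_{l'})|\le c_0\big(|q(\A_l)|+|x_i-x_j|\big).
\end{equation}

Put $\kappa'_0=1$ and $\eps_1=\sqrt{\eps/(2m)}$. For $1\le l<m$ define successively $\kappa_l=\min\{\kappa,\kappa'_{l-1}/(2c_0)\}$, and solve
\[
\vartheta_l'(t)=\eps_1\big(1+t^{-1}\cos\vartheta_l(t)\big),\qquad\vartheta_l(\kappa_l)=\tfrac\pi2,
\]
for decreasing $t$. Since $\vartheta_l'\ge\eps_1$ as long as $\vartheta_l\ge0$, and since $\int_0\dd t/t=\infty$, the solution reaches zero at some $\kappa'_l>0$. Extend it by $0$ to the left and by $\frac\pi2$ to the right, and evaluate it at $t=|q(\A_l)|/|x|$. Put $\vartheta_m=0$ and
\[
u_{\A_l}=\sin\vartheta_1\cdots\sin\vartheta_{l-1}\cos\vartheta_l,\qquad\kappa'=\kappa'_{m-1}/(2c_0).
\]
On $\supp u_{\A_l}$ we have $|q(\A_l)|\le\min\{\kappa,\kappa'_{l-1}/(2c_0)\}|x|$, and $|q(\A_{l'})|\ge\kappa'_{l-1}|x|$ for $l'<l$. So \textbf{(i)} follows from \eqref{merge}. Moreover,
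\[
\sum_l|\nabla u_{\A_l}|^2=\sum_l\sin^2\vartheta_1\cdots\sin^2\vartheta_{l-1}|\nabla\vartheta_l|^2 .
\]
Since $|\nabla t|\le|x|^{-1}$, we have $|\nabla\vartheta_l|^2\le2\eps_1^2\big(|x|^{-2}+|q(\A_l)|^{-2}\cos^2\vartheta_l\big)$, and $\nabla\vartheta_l=0$ where $t<\kappa'_l$. This proves \textbf{(ii)}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pair}]
Write $H_C=-\Delta+V$ on $\R^3$. If $E_C<0$, then $\lambda(h_C)=\infty$. If $E_C=0$, then $\lambda(h_C)=\frac14$ by the sharp Hardy inequality. This proves the first claim.

Let $C$ be resonant. For large $|q|$ the functions $|q|^{-1}\mp|q|^{-1-\nu/2}$ are a supersolution and a subsolution. The Hardy inequality at infinity gives the comparison principle for functions $v$ with $v/|q|\in L^2$. So $|q|\varphi$ lies between two positive constants for large $|q|$. Then $V\varphi\in L^1$, $V\varphi=O(|q|^{-3-\nu})$ and $\varphi=-(4\pi|q|)^{-1}*(V\varphi)$. Thus $|q|\varphi$ has a positive limit.

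Given $\eps>0$, choose $R$ with $||q|^2\varphi^2-1|\le\eps$ for $|q|\ge R$. For $\psi=\varphi f$ the ground state representation gives $h_C[\psi]\ge\int_{|q|>R}\varphi^2|\nabla f|^2$. On each ray $\int_R^\infty((f')^2+\omega^2r^2f^2)\dd r\ge\omega\int_R^\infty f^2\dd r$, by the bound for the Neumann oscillator on a half-line. Hence
\[
h_C[\psi]+\omega^2\||q|\psi\|^2\ge\frac{1-\eps}{1+\eps}\,\omega\int_{|q|>R}\psi^2 .
\]
If $\|\psi_\omega\|=1$ and $h_C[\psi_\omega]\le\omega\to0$, then every weak $H^1$ limit is a square integrable zero-energy solution. It vanishes because $\varphi\notin L^2$. So $\psi_\omega\to0$ in $L^2(B_R)$, and the last claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:zero}]
Put $\gamma=\arcsin\tau$. Since $\sin\gamma\cos\gamma<\gamma$, the equation
\begin{equation}\label{s}
s\cosh(s\pi/2)\sin\gamma\cos\gamma=\sinh(s\gamma)
\end{equation}
has a root $s>0$. Choose $v\in C_0^\infty(\R)$ with $\int((v')^2-s^2v^2)<0$. Let $\varrho$ be the norm in $\R^6$, write $|\xi_i|=\varrho\sin\gamma_i$ with $0\le\gamma_i\le\frac\pi2$, and put
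\[
\Psi=v(\log\varrho)\sum_{i=1,2}\frac{\sinh(s\gamma_i)}{|r_i||\xi_i|}=v(\log\varrho)\,\varrho^{-2}\Theta,\qquad\Theta\in L^2(\mathbb S^5).
\]
This function is smooth off $\{r_1=0\}\cup\{r_2=0\}$. The Laplacian in the two variables $|r_i|,|\xi_i|$ gives $\Delta\Psi=(v''+s^2v)\varrho^{-4}\Theta$ there. So, integrating off these subspaces, $\int\Psi(-\Delta\Psi)<0$.

On $\{r_1=0\}$ we have $\gamma_2=\gamma$. Expanding in $|r_1|$, we see that \eqref{s} makes the terms of order zero cancel:
\[
\Psi=\frac{f(|\xi_1|)}{|r_1|}+O(|r_1|),\qquad f(t)=t^{-1}v(\log t)\sinh(s\pi/2).
\]
The same holds near $\{r_2=0\}$. Let $G=\chi_\ell(r)f(|\xi|)$ with $\ell$ so small that the support condition holds and the functions $S_i=G_i/|r_i|$ have disjoint supports. Then $G_0=\Psi-S_1-S_2$ is Lipschitz, has compact support and is $O(|r_i|)$ near $\{r_i=0\}$.

Let $f_i\in L^2$ be the value of $-\Delta S_i$ off $\{r_i=0\}$. Integration by parts in $|r_i|$ and $\xi_i$ gives $\int S_if_i=\int|r_i|^{-2}|\nabla G_i|^2$. Green's formula gives $\int S_i(-\Delta G_0)=\int f_iG_0$ and $\int G_0(-\Delta G_0)=\int|\nabla G_0|^2$, since the boundary terms on $\{|r_i|=\eps\}$ are $O(\eps)$. Hence
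\[
\sum_{i=1,2}\int\Big(\frac{|\nabla G_i|^2}{|r_i|^2}+2f_iG_0\Big)+\int|\nabla G_0|^2=\int\Psi(-\Delta\Psi)<0 .
\]
The left-hand side is continuous in $G_0\in H^1$. As $\Pi$ has codimension three, $C_0^\infty(\R^6\setminus\Pi)$ is dense in $H^1$, and on this space the expression equals $Q$. If $\beta=1$, the approximating functions can be symmetrized.
\end{proof}

\end{document}
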